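\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmp}{Example}[section]
\theoremstyle{remark}
\newtheorem{note}{Note}
\newcommand{\R}{{\mathbb R}}

\title{On the Shortest Clasp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

When one rope is hooked over another and both are pulled tight, what shape
do they take? The natural guess is a pair of semicircles in perpendicular
planes, each centered at the tip of the other. This guess is wrong.
Starostin \cite{Sta} and Cantarella, Fu, Kusner, Sullivan and Wrinkle
\cite{CFKSW} found a shorter configuration, described by elliptic integrals,
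in which the tips do not touch and the curvature is unbounded. Its analogues
for ropes of bounded curvature were found in \cite{CFKS}. These clasps are
critical for length and have been presumed to be minimizers, but criticality
does not rule out shorter competitors. To our knowledge, the only ropelength
problems for linked curves that have been solved exactly are of the kind
treated in \cite{CKS}, whose solutions consist of circular arcs and straight
segments.

Our main result (Theorem~\ref{main}) is that the critical clasps are global
minimizers, for every opening angle and every curvature bound. No symmetry or
planarity is assumed of the competitors. For the usual notion of thickness,
and for Gehring's, the minimizer is unique. The curves themselves are not new;
the lower bound is. It comes from one inequality for linked curves
(Theorem~\ref{key}), which reduces the problem to matching the points of two
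intervals.

This solves the clasp problem for each of the curvature thicknesses $\sigma_k$
of Kusner and Sullivan \cite{KS}. They expected that tight knots would not
depend on the choice of $k\ge1$. For a clasp with parallel ends we find the
opposite: the minimizer always bends as sharply as it is allowed to. We also
prove their conjecture that a closed curve of length $L$ has a projection of
diameter at most $L/\pi$ (Theorem~\ref{proj}).

\section{Notation and Definitions}

We write $\bar p\in\R^2$ for the horizontal part of a point $p\in\R^3$, and
$z_A$ for the height along a curve $A$. The {\em horizontal length} of an arc
is the length of its projection to $\R^2$. Throughout we fix an angle
$\theta\in(0,\frac\pi2]$ and put $\tau:=\sin\theta$.

\begin{defn}
An {\em upper rope} is a curve $A\colon\R\to\R^3$, parameterized by arclength,
which outside some interval $[s_-,s_+]$ consists of two rays. These leave
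$A(s_\pm)$ in the directions $(\pm e\cos\theta,\sin\theta)$, for some unit
vector $e\in\R^2$. The {\em excess} of $A$ is
\begin{multline*}
E(A):=s_+-s_- -\cos\theta\; e\cdot\bigl(\bar A(s_+)-\bar A(s_-)\bigr)\\
-\sin\theta\,\bigl(z_A(s_+)+z_A(s_-)\bigr),
\end{multline*}
which is unchanged if the interval is enlarged. A {\em lower rope} $B$ is the
mirror image in the plane $z=0$ of an upper rope (with its own vector $e$),
and $E(B)$ is the excess of that upper rope.
\end{defn}

Up to a constant, $E(A)+E(B)$ is the length that remains when the four rays
are cut off by distant fixed planes perpendicular to them. It does not change
when both ropes are translated together.

If $A$ and $B$ are disjoint, the open set $U:=\{(s,t):z_B(t)>z_A(s)\}$ is
bounded, and $D(s,t):=\bar A(s)-\bar B(t)$ does not vanish on its boundary.
The {\em linking number} is the degree of $D$ on $U$ at the value $0$.
It counts with sign the crossings at which $B$ passes over $A$.

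\begin{defn}
A {\em clasp} is a pair $(A,B)$ of an upper and a lower rope, with nonzero
linking number, such that $|A(s)-B(t)|\ge1$ for all $s$ and $t$. It has
{\em stiffness} $\lambda>0$ if both ropes are $C^{1,1}$ with curvature at most
$1/\lambda$. Every clasp has stiffness $0$. Its excess is $E(A)+E(B)$.
\end{defn}

\begin{note}
The thickness $\sigma_k$ of \cite{KS} is the smaller of $k$ times the least
radius of curvature and the least length of a chord normal to the curve at
both ends. So a linked pair with $\sigma_k\ge1$ is a clasp of stiffness $1/k$.
The usual thickness \cite{LSDR} corresponds to $\lambda=\frac12$, and
Gehring's, which only keeps different components apart, to $\lambda=0$.
We put no condition on the distance from a rope to itself, because the
minimizers will satisfy it anyway.
\end{note}

\begin{note}
The simple clasp of \cite{CFKSW} consists of two linked arcs in a slab
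$|z|\le h$, one attached to the ceiling and one to the floor. Adding vertical
rays does not bring the arcs closer together. It produces a clasp with
$\theta=\frac\pi2$, and the total length of the arcs is $4h$ plus its excess.
\end{note}

We record a slope angle $\alpha\in[0,\frac\pi2)$ by its sine $u$, and write
$$m(u):=\tan\alpha,\qquad S(u):=\sec\alpha,$$
so that $m=uS$ and $dS=u\,dm$. Finally, let
$$c(u,v):=\sqrt{1+m(u)^2+m(v)^2}=\sqrt{S(u)^2+S(v)^2-1}.$$

\section{The Profile of a Rope}

Given an upper rope $A$, let $\xi(s)$ be horizontal length along $A$, measured
with sign from any base point. The plane curve $(\xi,z_A)$ is the
{\em development} of $A$, obtained by unrolling the vertical cylinder through
it. (Cones are unrolled in a similar way in \cite{CKS}.) It has unit tangent
$(\cos\varphi,\sin\varphi)$, where $\varphi\in[-\frac\pi2,\frac\pi2]$ is the
angle of elevation of $A'$. For $|m|<\tan\theta$ put
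$$H(m):=\max_s\bigl(m\xi(s)-z_A(s)\bigr).$$
This function is finite and convex, hence locally Lipschitz.

\begin{defn}
The {\em profile} of $A$ is the function
$$P(u):=\tfrac12\bigl(H(m(u))+H(-m(u))\bigr),\qquad 0\le u<\tau.$$
The profile $Q$ of a lower rope $B$ is that of its mirror image.
\end{defn}

The profile does not depend on the base point. Directly from the definition,
if a subarc of $A$ has horizontal length $X$ and both ends at height $\ell$,
and a subarc of $B$ has horizontal length $Y$ and both ends at height $\ell'$,
then
\begin{equation}\label{width}
m(u)\,X\le2\bigl(P(u)+\ell\bigr),\qquad m(v)\,Y\le2\bigl(Q(v)-\ell'\bigr).
\end{equation}
The excess is controlled by a form of the Cauchy--Crofton formula.

\begin{lem}\label{cauchy}
We have $E(A)\ge2\int_0^\tau P(u)\,du$. Equality holds if and only if the
development is convex and, in case $\theta<\frac\pi2$, the projection $\bar A$
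runs monotonically along a line.
\end{lem}

\begin{proof}
Let $f_\alpha:=\xi\sin\alpha-z_A\cos\alpha$, and let $V(\alpha)$ be its total
variation on $[s_-,s_+]$. Since $f_\alpha'=\sin(\alpha-\varphi)$, the integral
of $V$ over $[-\theta,\pi-\theta]$ is $2(s_+-s_-)$. For $|\alpha|<\theta$ the
maximum of $f_\alpha$ is attained in $[s_-,s_+]$, so
$$V(\alpha)\ge2H(\tan\alpha)\cos\alpha-f_\alpha(s_+)-f_\alpha(s_-).$$
For $\theta\le\alpha\le\pi-\theta$ we use
$V(\alpha)\ge f_\alpha(s_+)-f_\alpha(s_-)$. Integrating gives
\begin{multline*}
s_+-s_-\ge2\int_0^\tau P\,du+\cos\theta\,\bigl(\xi(s_+)-\xi(s_-)\bigr)\\
+\sin\theta\,\bigl(z_A(s_+)+z_A(s_-)\bigr).
\end{multline*}
Equality here means that $f_\alpha$ first rises and then falls for
$|\alpha|<\theta$, and only rises for the other $\alpha$. That is, $\varphi$ is
nondecreasing from $-\theta$ to $\theta$. Finally,
$\xi(s_+)-\xi(s_-)\ge e\cdot(\bar A(s_+)-\bar A(s_-))$, with equality just when
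$\bar A$ runs monotonically in the direction $e$.
\end{proof}

Stiffness enters only through the next lemma.

\begin{lem}\label{stiff}
Suppose $A$ has curvature at most $1/\lambda$ (with no condition if
$\lambda=0$), and let $\xi_0$ be the value of $\xi$ at a lowest point. Then
$$H(\pm m(u))\ge\pm m(u)\,\xi_0+P(0)+\lambda\bigl(S(u)-1\bigr).$$
In particular, $P(u)\ge P(0)+\lambda(S(u)-1)$.
\end{lem}

\begin{proof}
The lowest point, say $s=0$, has height $-P(0)$. This settles the case
$\lambda=0$. Otherwise $\varphi(0)=0$, so $|\varphi(s)|\le|s|/\lambda$.
Let $u=\sin\alpha$. Between $s=0$ and $s=\lambda\alpha$, the function
$m(u)\xi-z_A$ increases by
$$S(u)\int_0^{\lambda\alpha}\sin(\alpha-\varphi)\,ds
\ge S(u)\int_0^{\lambda\alpha}\sin(\alpha-s/\lambda)\,ds
=\lambda\bigl(S(u)-1\bigr).$$
For the other sign, go backwards along $A$.
\end{proof}

\section{The Profiles of Linked Ropes}

We now compare the profiles of the two ropes in a clasp. First we need a fact
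about plane arcs which cross. Its proof ends with a familiar variance
computation.

\begin{lem}\label{cross}
Let two plane arcs have lengths at most $2a$ and $2b$, where $a,b>0$. Suppose
each endpoint of the first is at distance at least $\sqrt{a^2+b^2}$ from each
endpoint of the second. If their algebraic intersection number is nonzero,
then they are perpendicular segments of lengths $2a$ and $2b$ which bisect
each other.
\end{lem}

\begin{proof}
Call the endpoints $p_0,p_1$ and $q_0,q_1$. Move each point of the first arc
in a straight line to the point which divides the chord $p_0p_1$ in the same
proportion as it divides the length of the arc. The initial and final positions
lie within distance $a$ of one and the same $p_i$. So the moving point does
too, and it never meets $q_0$ or $q_1$. Do the same with the second arc. The
intersection number is preserved, so the two chords meet.

Write their common point as $\sum x_ip_i=\sum y_jq_j$, with nonnegative weights
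satisfying $x_0+x_1=y_0+y_1=1$. Expanding about this point gives
$$a^2+b^2\le\sum_{i,j}x_iy_j\,|p_i-q_j|^2
=x_0x_1|p_0-p_1|^2+y_0y_1|q_0-q_1|^2\le a^2+b^2.$$
Hence all the weights equal $\frac12$, the chords have lengths $2a$ and $2b$,
and the four distances $|p_i-q_j|$ are equal.
\end{proof}

\begin{thm}\label{key}
The profiles of any clasp satisfy
$$P(u)+Q(v)\ge c(u,v),\qquad 0\le u,v<\tau.$$
Suppose equality holds for some $u,v>0$, and put $a:=m(u)/c(u,v)$ and
$b:=m(v)/c(u,v)$. Then some component of $\{z_A<m(u)a-P(u)\}$ and some
component of $\{z_B>Q(v)-m(v)b\}$ project monotonically onto perpendicular
segments of lengths $2a$ and $2b$ which bisect each other.
\end{thm}

\begin{proof}
By continuity we may take $u,v>0$. Abbreviate $m=m(u)$ and $n=m(v)$, and write
$c$, $P$, $Q$ for $c(u,v)$, $P(u)$, $Q(v)$. Suppose that
$\delta:=c-P-Q\ge0$. We must show that $\delta=0$ and find the two arcs.
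Consider the heights
$$\ell':=Q-\frac{n^2}c=\frac{S(u)^2}c-P-\delta,\qquad
\ell:=\ell'-\frac1c=Q-\frac{S(v)^2}c.$$
By \eqref{width}, a subarc of $A$ with both ends at height $\ell$ has
horizontal length at most $2a-2\delta/m$. A subarc of $B$ with both ends at
height $\ell'$ has horizontal length at most $2b$.

We claim that whenever $B(t)$ lies vertically above $A(s)$, we have
$z_A(s)<\ell$ and $z_B(t)>\ell'$. Indeed, $B(t)$ is higher than $A(s)$ by at
least $1$. Follow $B$ from $t$ in both directions until it first descends to
height $z_A(s)+1/S(v)$. Both points reached are at distance at least $1$ from
$A(s)$, hence at horizontal distance at least $n/S(v)$. So the subarc between
them has horizontal length at least $2n/S(v)$, and \eqref{width} gives
$$\frac{n^2}{S(v)}\le Q-z_A(s)-\frac1{S(v)}.$$
That is, $z_A(s)\le Q-S(v)$, which is less than $\ell$ because $S(v)<c$.
Exchanging the roles of the ropes gives $z_B(t)\ge S(u)-P>\ell'$, as claimed.

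Since $\ell<\ell'$, the open set $\{z_A<\ell\}\times\{z_B>\ell'\}$ lies in $U$.
By the claim, it contains all the zeros of $D$ in $U$, which form a compact set.
The linking number is therefore the sum of the degrees of $D$ on its
components, and on one of these rectangles $I\times J$ the degree is nonzero.
In other words, the plane arcs $\bar A|_I$ and $\bar B|_J$ have nonzero
intersection number.

The ends of $A|_I$ and the ends of $B|_J$ differ in height by exactly $1/c$.
Their horizontal distances are thus at least
$$\sqrt{1-1/c^2}=\sqrt{a^2+b^2}.$$
Now Lemma~\ref{cross} applies. In particular $\bar A|_I$ has length $2a$, so
$\delta=0$ and $\ell=ma-P$.
\end{proof}

\begin{note}
For $\lambda=0$ it remains to minimize $\int P+\int Q$ subject to
$P(u)+Q(v)\ge c(u,v)$. This is the Kantorovich dual of a transport problem
between two copies of $[0,\tau]$ (see \cite{Vil}). The mixed derivative of $c$
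is negative, so the classical solution pairs the intervals in opposite order,
$u+v=\tau$. This is the relation between touching points that \cite{CFKSW}
obtained from a balance of forces. We will not need any transport theory, since
the optimal profiles can be written down.
\end{note}

\section{The Model Clasps}

The curves in this section are the critical clasps of \cite{CFKSW} and
\cite{CFKS}. We construct them from their profiles and verify everything we
use. Let
$$\rho(u,v):=\frac{\partial c}{\partial S(u)}=\frac{S(u)}{c(u,v)}
=\sqrt{\frac{1-v^2}{1-u^2v^2}}.$$
This is nondecreasing in $u$ and strictly decreasing in $v$, with
$\rho(u,0)=1$. For $0<w\le\tau/2$ let
$$\Lambda(w):=\frac{c(w,\tau-w)-S(\tau-w)}{S(w)-1}
=\frac{S(w)+1}{c(w,\tau-w)+S(\tau-w)}.$$
The first expression is the average of $\rho(u,\tau-w)$ over $0\le u\le w$ with
respect to $dS(u)$. So $\Lambda$ is continuous and strictly increasing, tends
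to $\cos\theta$ as $w\to0$, and satisfies $\Lambda(w)\le\rho(w,\tau-w)$.
The second expression shows that $\Lambda(\tau/2)>\frac45$.

\begin{defn}\label{model}
Let $0\le\lambda\le1$. Put $w:=0$ if $\lambda\le\cos\theta$, and $w:=\tau/2$ if
$\lambda\ge\Lambda(\tau/2)$. Otherwise define $w$ by $\Lambda(w)=\lambda$. Set
$$g(u):=\begin{cases}
\lambda,&0\le u<w,\\
\rho(u,\tau-u),&w\le u<\tau-w,\\
1,&\tau-w\le u<\tau.
\end{cases}$$
The {\em model profile} $P_*$ is the continuous solution of $dP_*=g\,dS$ with
$$2P_*(\tfrac\tau2)=c(\tfrac\tau2,\tfrac\tau2)\ \text{ if }w<\tfrac\tau2,
\qquad P_*(0)+P_*(w)=S(w)\ \text{ if }w=\tfrac\tau2.$$
For $\lambda>1$ we instead set $g:=\lambda$ and $P_*:=\frac12+\lambda(S-1)$.
\end{defn}

In every case $g$ is nondecreasing and $g\ge\lambda$.

\begin{lem}\label{feas}
The function $F(u,v):=P_*(u)+P_*(v)-c(u,v)$ is nonnegative on $[0,\tau)^2$.
For $\lambda\le1$, we have $F(u,\tau-u)=0$ when $w<u<\tau-w$, and $F(u,0)=0$
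when $\tau-w\le u<\tau$.
\end{lem}

\begin{proof}
The function $F$ is symmetric, and
\begin{equation}\label{dF}
\partial F/\partial S(u)=g(u)-\rho(u,v).
\end{equation}
If $\lambda>1$ this is positive, so $F\ge F(0,0)=0$. Now let $\lambda\le1$.

If $w<\tau/2$, then \eqref{dF} shows that $F(u,\tau-u)$ is constant for
$w<u<\tau-w$, and it vanishes at $u=\tau/2$. If $w>0$, then
\begin{equation}\label{Fw}
F(w,\tau-w)-F(0,\tau-w)=\bigl(\lambda-\Lambda(w)\bigr)\bigl(S(w)-1\bigr).
\end{equation}
So $F(\tau-w,0)=0$ when $0<w<\tau/2$, and the same holds by definition when
$w=\tau/2$. By \eqref{dF}, $F(u,0)$ is then zero for $u\ge\tau-w$, and it is
nonincreasing in $u$. Thus $F(u,0)\ge0$ for all $u$ whenever $w>0$.

By \eqref{dF} again, $F$ is a concave function of $S(u)$ for $u\in[0,w]$, and
is nondecreasing in $u$ for $u\ge\tau-w$. The same is true in $v$. So it
remains to check $F\ge0$ when $u$ and $v$ both lie in $[w,\tau-w]$.
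If $w=\tau/2$, this follows from \eqref{Fw}. Otherwise, by continuity, we may
take $u$ and $v$ in the open interval. There \eqref{dF} equals
$\rho(u,\tau-u)-\rho(u,v)$, which has the sign of $u-(\tau-v)$. Hence
$F(u,v)\ge F(\tau-v,v)=0$.
\end{proof}

\begin{defn}
Let $A_*$ be the boundary of the convex region in the $xz$-plane where
$z\ge m(u)|x|-P_*(u)$ for all $u\in[0,\tau)$. Let $B_*$ be its image in the
$yz$-plane under $(x,0,z)\mapsto(0,x,-z)$. The pair $(A_*,B_*)$ is the
{\em model clasp}.
\end{defn}

\begin{prop}\label{isclasp}
The model is a clasp of stiffness $\lambda$. Both ropes have profile $P_*$,
and its excess is $4\int_0^\tau P_*\,du$.
\end{prop}

\begin{proof}
We have $dP_*/dm=x(u)$, where $x(u):=ug(u)$ is increasing. So $P_*$ extends to
an even convex function of $m$, and $A_*$ is the graph of its Legendre
transform. The right half of $A_*$ has slope $m(u)$ at abscissa $x(u)$, with a
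straight segment wherever $x$ jumps, and $H(\pm m(u))=P_*(u)$.

Along this half, $ds=S\,dx$ and $d\varphi=S\,du$. Since $g$ is nondecreasing
and at least $\lambda$, we have $dx\ge\lambda\,du$, so the curvature is at most
$1/\lambda$. Since $x$ is Lipschitz near $u=\tau$, the curve reaches the angle
$\theta$ after a finite length, at abscissa $\tau\max(1,\lambda)$. It continues
from there as a ray.

Take points $(x,0,z)\in A_*$ and $(0,y,z')\in B_*$. If either lies on a
vertical ray, then $|x|$ or $|y|$ is at least $1$. Otherwise they lie on
supporting lines $m(u)|x|-z=P_*(u)$ and $m(v)|y|+z'=P_*(v)$, where we allow the
value $\tau$ by continuity if $\tau<1$. Lemma~\ref{feas} gives
$$m(u)|x|+m(v)|y|+(z'-z)\ge c(u,v)=\bigl|(m(u),m(v),1)\bigr|,$$
so the points are at distance at least $1$ by Cauchy--Schwarz.

The projections of the two ropes cross once, transversally, at the origin.
There $B_*$ is higher by $2P_*(0)\ge1$, so the linking number is $\pm1$. The
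excess is given by the equality case of Lemma~\ref{cauchy}.
\end{proof}

\begin{note}
Each model rope is convex and turns through $2\theta\le\pi$. The only chords
normal to it at both ends join two vertical rays, and have length at least $2$.
So the model of stiffness $1/k$ has $\sigma_k\ge1$.
\end{note}

\section{Shortest Clasps}

For $0\le\omega\le\tau/2$, define
$$\Phi(\omega):=2\int_\omega^{\tau-\omega}c(u,\tau-u)\,du
+4\bigl(\theta-\arcsin(\tau-\omega)\bigr)+4\lambda(\arcsin\omega-\omega).$$

\begin{thm}\label{main}
For every $\theta\in(0,\frac\pi2]$ and $\lambda\ge0$, the model clasp has the
least excess among all clasps of stiffness $\lambda$. This excess is
$$\Phi(w)=\max\Phi\ \text{ if }\lambda\le1,\qquad
2\tau+4\lambda(\theta-\tau)\ \text{ if }\lambda\ge1.$$
If $\lambda<\Lambda(\tau/2)$, and in particular if $\lambda\le\frac45$, then
every minimizer is congruent to the model.
\end{thm}

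\begin{proof}
Let $(A,B)$ be a clasp of stiffness $\lambda$, with excess $E$. By
Lemma~\ref{cauchy}, $E/2\ge\int_0^\tau(P+Q)\,du$. For $\lambda\ge1$, use
Lemma~\ref{stiff} on the whole interval, together with $P(0)+Q(0)\ge1$.
This gives $E\ge2\tau+4\lambda(\theta-\tau)$, with equality for the model.

For $\lambda\le1$, use Lemma~\ref{stiff} only on $[0,\omega]$ and regroup:
\begin{align*}
\frac E2\ge{}&\int_\omega^{\tau-\omega}\bigl(P(u)+Q(\tau-u)\bigr)\,du
+2\lambda\int_0^\omega\bigl(S(u)-1\bigr)\,du\\
&+\int_{\tau-\omega}^\tau\bigl(P(u)+Q(0)\bigr)\,du
+\int_{\tau-\omega}^\tau\bigl(P(0)+Q(v)\bigr)\,dv.
\end{align*}
Theorem~\ref{key} bounds the integrands involving $P$ and $Q$, and since
$c(u,0)=S(u)$ we get $E\ge\Phi(\omega)$. For the model, with $\omega=w$, every
step is an equality by Lemma~\ref{feas} and Proposition~\ref{isclasp}.
This proves minimality and the formulas.

Now suppose $\lambda<\Lambda(\tau/2)$, so that $w<\tau/2$, and let $E=\Phi(w)$.
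Equality holds in Lemma~\ref{cauchy}, so both developments are convex. Since
the profiles are continuous, equality also holds pointwise in each inequality
we integrated.

We first find the profiles. For $w<u<\tau-w$, the nonnegative function
$P(\cdot)+Q(\tau-u)-c(\cdot,\tau-u)$ vanishes at $u$. Thus
$dP=\rho(u,\tau-u)\,dS$ wherever $P$ is differentiable in this range. The other
equalities give $dP=\lambda\,dS$ for $u<w$ and $dP=dS$ for $u>\tau-w$. So
$P-P_*$ is constant, and likewise $Q-P_*$. The two constants have sum zero, and
after a vertical translation $P=Q=P_*$.

Next apply the equality case of Theorem~\ref{key} to $(u,\tau-u)$, for
$w<u<\tau-w$. Here $a=x(u)$. By convexity, the resulting arcs of $A$ are entire
sublevel sets of the height. They are therefore nested, and their projections
lie on a single line. The same holds for $B$. Take these perpendicular lines as
the $x$- and $y$-axes, so that $\xi=x$ along the arcs of $A$. The endpoints of
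these arcs show that $H(\pm m(u))\ge P(u)$. As $P(u)$ is the mean of these two
numbers,
\begin{equation}\label{even}
H(m(u))=H(-m(u))=P_*(u).
\end{equation}
If $w=0$, we now know \eqref{even} for all $u$, and we know that $\bar A$
follows the $x$-axis for $|\xi|\le\tau$. We show the same for $w>0$.

For $u\le w$, both inequalities for $H$ in Lemma~\ref{stiff} are equalities.
By continuity \eqref{even} holds at $u=w$, so $\xi_0=0$, and then \eqref{even}
holds on $[0,w]$. Thus the lowest point of $A$ is on the $z$-axis. So is the
highest point of $B$, which has height $Q(0)$.

For $\tau-w<u<\tau$, follow $A$ from its lowest point, in either direction,
until it reaches height $Q(0)-1/S(u)$. To avoid the highest point of $B$, it
must then be at distance at least $u$ from the $z$-axis, so $|\xi|\ge u$.
Hence
$$H(\pm m(u))\ge m(u)u+1/S(u)-Q(0)=S(u)-Q(0)=P(u).$$
Again equality must hold for both signs. This gives \eqref{even}, and shows
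that $|\xi|=u$ equals the distance from the axis. So $\bar A$ is straight up to
that point, and letting $u\to\tau$ we see it follows the $x$-axis for
$|\xi|\le\tau$.

A convex development is determined by $H$, so that of $A$ is $A_*$, and $A$
coincides with $A_*$ up to the start of the rays. The rest of $A$ is vertical
if $\theta=\frac\pi2$, and otherwise stays in the $xz$-plane by
Lemma~\ref{cauchy}. Thus $A=A_*$, and in the same way $B=B_*$.
\end{proof}

\begin{cor}
Let $\theta=\frac\pi2$.
\begin{enumerate}
\item For Gehring's thickness, the least excess of a clasp is
$$2\int_0^1\sqrt{\frac{1-u^2(1-u)^2}{u(1-u)(1+u)(2-u)}}\;du\approx4.2629,$$
and the unique minimizer has unbounded curvature.
\item For $\sigma_2$, the least excess is $\Phi(w)\approx4.2630$, where
$w\approx0.133$. The unique minimizer has curvature exactly $2$ near its tips.
\item For $\sigma_1$, the two semicircles are a minimizer, with excess
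$2\pi-2\approx4.2832$.
\end{enumerate}
In the first two cases the tips of the ropes do not touch.
\end{cor}

\begin{proof}
Take $\lambda=0,\frac12,1$ in the theorem. The radius of curvature of the model
is $dx/du$. For $\lambda=0$ we have $x(u)\sim\sqrt2\,u^{3/2}$ near the tip, and
for $\lambda>0$ we have $w>0$ and $x(u)=\lambda u$ there. The tips are at
distance $1+F(0,0)$. When $\lambda<1$, the nonnegative function $F(u,0)$ is
strictly decreasing near $u=0$ by \eqref{dF}, so $F(0,0)>0$.
\end{proof}

\section{Projections of Closed Curves}

Kusner and Sullivan \cite[Section~3]{KS} conjectured the following theorem,
which for plane curves follows from Crofton's formula. It is independent of the
preceding sections, and we know of no earlier proof. The round circle shows
that the constant is sharp.

\begin{thm}\label{proj}
A closed curve $\gamma\subset\R^n$ of length $L$, with $n\ge2$, has an
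orthogonal projection to a hyperplane whose diameter is at most $L/\pi$.
Unless $\gamma$ is planar, the diameter can be made strictly smaller.
\end{thm}

\begin{proof}
Let $T$ be the unit tangent, and let $\langle\cdot\rangle$ denote the average
with respect to arclength. Choose orthonormal coordinates in which the matrix
$\langle T_iT_j\rangle$ is diagonal, with entries $\mu_1\ge\mu_2\ge\cdots$.
Their sum is $1$, and $\mu_3=0$ exactly when $\gamma$ is planar. (Put $\mu_3=0$
if $n=2$.)

Because $\gamma$ is closed, every chord has the form $\frac L2x$ with
$x=\langle fT\rangle$, where $f=1$ on one of the arcs it cuts off and $f=-1$ on
the other. We have $x_i=0$ if $\mu_i=0$, and Bessel's inequality gives
\begin{equation}\label{bessel}
\sum_{\mu_i>0}x_i^2/\mu_i\le1.
\end{equation}
Let $q:=4/\pi^2$. We need a projection under which every such $x$ has squared
length at most $q$. If $\mu_2<q$, project along the first axis; by
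\eqref{bessel} the squared length is at most $\mu_2$.

So suppose $\mu_2\ge q$. Averaging over the unit vectors in the plane of the
first two axes, we find one, $e$, with
$$\langle|T\cdot e|\rangle\le\tfrac2\pi\Bigl\langle\sqrt{T_1^2+T_2^2}\Bigr\rangle
\le\sqrt{q(1-\mu_3)}.$$
Project along the line in that plane perpendicular to $e$. With $t:=x\cdot e$
we have $t^2\le q(1-\mu_3)$, and \eqref{bessel} gives
$\sum_{i\ge3}x_i^2\le\mu_3(1-t^2/\mu_1)$. The squared length of the image of
$x$ is therefore at most
$$\mu_3+t^2\Bigl(1-\frac{\mu_3}{\mu_1}\Bigr)
\le q+\mu_3\Bigl(1-q-q\,\frac{1-\mu_3}{\mu_1}\Bigr).$$
Now $(1-\mu_3)/\mu_1\ge1+\mu_2/\mu_1\ge1/(1-q)$, since $\mu_2\ge q$ and
$\mu_1\le1-q$. As $q>(1-q)^2$, the last bracket is negative.
\end{proof}

\section{Shortest Closed Links}

Theorem~\ref{main} concerns open ropes. It shows that the analogue for clasps
of the curvature bound conjectured in \cite[Section~7]{KS} is false, but it does
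not decide that conjecture for knots.

The natural closed link to try next is the Borromean rings. The critical
configuration found in \cite{CFKSW} contains arcs of the clasp curves, and is
believed to be minimizing. We have not proved this. Our argument uses a single
vertical direction, whereas the Borromean rings clasp one another along three
different axes. One would first have to recover those axes, for an arbitrary
competitor, from the triple linking number.

\begin{thebibliography}{CFKSW}

\bibitem[CFKS]{CFKS}
Jason Cantarella, Joseph H.~G. Fu, Robert~B. Kusner, and John~M. Sullivan.
\newblock Ropelength criticality.
\newblock {\em Geom. Topol.} {\bf 18}(2014), 1973--2043.

\bibitem[CFKSW]{CFKSW}
Jason Cantarella, Joseph H.~G. Fu, Robert~B. Kusner, John~M. Sullivan, and
Nancy~C. Wrinkle.
\newblock Criticality for the Gehring link problem.
\newblock {\em Geom. Topol.} {\bf 10}(2006), 2055--2115.

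\bibitem[CKS]{CKS}
Jason Cantarella, Robert~B. Kusner, and John~M. Sullivan.
\newblock On the minimum ropelength of knots and links.
\newblock {\em Invent. Math.} {\bf 150}(2002), 257--286.

\bibitem[KS]{KS}
Robert~B. Kusner and John~M. Sullivan.
\newblock On distortion and thickness of knots.
\newblock In {\em Topology and Geometry in Polymer Science}, pages 67--78.
Springer, 1998.

\bibitem[LSDR]{LSDR}
Richard~A. Litherland, Jon Simon, Oguz Durumeric, and Eric Rawdon.
\newblock Thickness of knots.
\newblock {\em Topology Appl.} {\bf 91}(1999), 233--244.

\bibitem[Sta]{Sta}
Eugene~L. Starostin.
\newblock A constructive approach to modelling the tight shapes of some linked
structures.
\newblock {\em Forma} {\bf 18}(2003), 263--293.

\bibitem[Vil]{Vil}
C\'edric Villani.
\newblock {\em Topics in Optimal Transportation}.
\newblock Amer. Math. Soc., 2003.

\end{thebibliography}

\end{document}
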